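# Chirality order and logarithmic decrease of the critical temperatures in the classical XXZ antiferromagnet on a triangular lattice: rigorous bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical XXZ antiferromagnet on the triangular lattice, with exchange anisotropy $\lambda$. We prove that the chirality has long-range order for every $\lambda\in[0,1)$, at all temperatures below $c\,(1+|\ln(1-\lambda)|)^{-5}$. We also prove that both the chiral and the Berezinskii-Kosterlitz-Thouless critical temperature are at most $C/|\ln(1-\lambda)|$ near the isotropic point. Above this temperature, spin and chirality correlations are summable in every Gibbs state. The transition lines therefore cannot meet at a finite temperature as $\lambda\to1$. The upper bound has the order predicted by the renormalization group. No correlation inequalities of ferromagnetic type are used.

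## I. Introduction

Frustration gives a planar magnet two ways of ordering. In the triangular antiferromagnet (TAF) the three sublattices form a 120° pattern, which has both a direction and a sense of rotation, the chirality. The direction can only undergo a Berezinskii-Kosterlitz-Thouless (BKT) transition, while the chirality can acquire long-range order. For XY spins, simulations [1,2] and a domain-wall argument [3] place $T_{\rm BKT}$ slightly below the chiral temperature $T_c$.

Capriotti, Vaia, Cuccoli and Tognetti [4] found both transitions in simulations of the XXZ model at four anisotropies. Between $\lambda=0$ and $0.99$, their $T_c$ falls only from 0.412 to 0.320, and $T_{\rm BKT}$ from 0.403 to 0.305. The limit $\lambda\to1$ has been disputed since. Stephan and Southern [5] concluded that the transition lines meet at a finite temperature. Misawa and Motome [6] reached $\lambda=0.9999$, where $T_c=0.290(5)$, and argued that the lines go to zero, noting that the case of the chirality is less clear. Without frustration the prediction is $T_{\rm BKT}\sim1/|\ln(1-\lambda)|$ [7].

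Recent rigorous work concerns the square lattice. The isotropic ferromagnet has exponential decay at all temperatures [8,9], and projective models have faster-than-power decay [10]. The easy-plane ferromagnet has a BKT phase [11]. Pei [12] showed that its onset temperature is $O(|\ln(1-\lambda)|^{-1/2})$. The predicted order was reached for spins confined to a hemisphere [11] and, using estimates from [13], for spins with at least four components [12]. The three-component results of [8,9,11,12] use ferromagnetic positivity, which the TAF lacks. For the TAF we know of a variational analysis of chirality walls [14], but of no proof of chirality order.

In this paper we prove, for $\lambda<1$ close to 1,

$$\frac{c}{|\ln(1-\lambda)|^{5}}\le T_c\le\frac{C}{|\ln(1-\lambda)|},\qquad T_{\rm BKT}\le\frac{C}{|\ln(1-\lambda)|},\tag{1}$$

and that $T_c>0$ for every $\lambda\in[0,1)$.

Section II defines the model and states the theorems. Section III shows that the spin stiffness of the isotropic model is small beyond the length $e^{C/T}$. In Sec. IV the theorems are proved and (1) is deduced. Section V lists what remains open.

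## II. The XXZ model

### A. Definition of the model

Unit vectors $s_i$ on the triangular lattice have the energy

$$\mathcal H=\sum_{\langle ij\rangle}\big(s_i^xs_j^x+s_i^ys_j^y+\lambda s_i^zs_j^z\big).$$

We put $\beta=1/T$ and $\delta=1-\lambda$, and $ds_i$ is the uniform probability measure on the sphere. Constants $C,c>0$ are absolute unless stated otherwise, and may change from line to line. The $L^p$ norm in the current measure is $\|\cdot\|_p$.

### B. Ground state properties

Each triangle has one corner on each sublattice $A,B,C$. With $\Sigma_\triangle=s_A+s_B+s_C$, we have $\mathcal H=\sum_\triangle h_\triangle$ up to a constant, where

$$h_\triangle=\tfrac14\big(|\Sigma_\triangle|^2-\delta(\Sigma^z_\triangle)^2\big)+\tfrac\delta4\sum_{i\in\triangle}(s_i^z)^2 .$$

For $0<\delta\le1$ the Cauchy-Schwarz inequality gives $h_\triangle\ge|\Sigma_\triangle|^2/12$. Moreover, $h_\triangle$ vanishes exactly on the 120° patterns in the $xy$ plane. On these the staggered chirality

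$$\kappa_\triangle=\tfrac{2}{3\sqrt3}\,(s_A\times s_B+s_B\times s_C+s_C\times s_A)^z\in[-1,1]$$

equals $\pm1$.

Let $\Gamma$ be the group formed by the identity and the rotations by $\pi$ about the coordinate axes. It preserves $\mathcal H$. A function is *odd* if some element of $\Gamma$ reverses its sign. The spin components and $\kappa_\triangle$ are odd.

### C. Phase transitions

Let $T_c$ be the supremum of the temperatures at which $\langle\kappa_\triangle\rangle\ne0$ for some triangle and some infinite-volume Gibbs state. Let $T_{\rm BKT}$ be the supremum of those at which $\sum_j|\langle s_i^xs_j^x+s_i^ys_j^y\rangle|=\infty$ for some site $i$ and some Gibbs state. The supremum of the empty set is 0.

**Theorem 1.** *For every $\gamma>0$ there is $C_\gamma$ such that the following holds with $\xi=e^{C_\gamma(1+\beta)}$. Let $|1-\lambda|\le\xi^{-3}$, and let $F$ be an odd function of the spins of one triangle, with $|F|\le1$. Conditionally on any values of the spins at distance greater than $R$ from that triangle,*

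$$|\langle F\rangle|\le(\xi/R)^\gamma .$$

**Theorem 2.** *If $0\le\lambda<1$ and $\beta\ge C(1+|\ln(1-\lambda)|)^5$, every periodic Gibbs state satisfies $\langle\kappa_\triangle\kappa_{\triangle'}\rangle\ge\frac12$ for all triangles $\triangle,\triangle'$.*

Periodic means invariant under a finite-index group of translations. This includes all limits of periodic boundary conditions.

## III. Renormalization of the spin stiffness

In this section $\lambda=1$ and $\bar\beta=2+\beta$. The use of non-commuting rotations to lower the cost of a twist is due to [8], and a stiffness iteration for O(4) appears in [13]. We use no result of those papers. The iteration below needs only SO(3) invariance and smoothness of the local interaction.

### A. Block free energies

Identify the lattice with $\mathbb Z^2$, each unit square consisting of two triangles. A *cell* of side $\ell$, a power of 2, is a closed square $K$ of the grid $\ell\mathbb Z^2$. Its free energy

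$$W_K=-\ln\int e^{-\beta\sum_{\triangle\subset K}h_\triangle}\prod_{i\in{\rm int}K}ds_i$$

is a smooth SO(3)-invariant function of the spins on $\partial K$.

For a real Lipschitz function $f$ and an axis $a$, put

$$L_i^a=(s_i\times e_a)\cdot\nabla_{s_i},\qquad X_f^a=\sum_if(i)L_i^a,\qquad L^a=\sum_iL^a_i .$$

The flow of $X_f^a$ rotates each spin by an angle proportional to $f(i)$, and preserves $\prod ds_i$. We have $[X_f^a,X_g^b]=\epsilon_{abd}X^d_{fg}$. A triple $F^a$ is a *vector* if $L^aF^b=\epsilon_{abd}F^d$. The triple $X_f^aW_K$ is a vector, and it does not change if a constant is added to $f$.

Define

$$\rho(\ell)=\sup\,(X_f^a)^2W_K,\qquad B(\ell)=1+\sup\,|X^{a_1}_{f_1}\cdots X^{a_m}_{f_m}W_K|\quad(1\le m\le3).$$

The suprema run over all boundary spins, all axes, and all functions on $K$ bounded by 1 with Lipschitz constant at most $1/\ell$. Thus $\rho\ge0$ is the largest stiffness that any boundary condition can produce. Clearly $\rho(1),B(1)\le C\bar\beta$.

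Let $Q$ be a cell of side $N$, tiled by cells $K$ of side $\ell$, and put $W=\sum_KW_K$ and $S_f^a=X_f^aW$. Fix the spins on $\partial Q$. Let $\langle\cdot\rangle$ be the average, with weight $e^{-W}$, over the other spins on the boundaries of the small cells. Differentiation and integration by parts give

$$(X_f^a)^2W_Q=\langle(X_f^a)^2W\rangle-{\rm Var}\,S^a_f,\tag{2}$$

$$\langle S^a_gF\rangle=\langle X^a_gF\rangle\quad\text{if }g=0\text{ on }\partial Q.\tag{3}$$

We write $\bar\rho=1+\rho(\ell)$ and $B=B(\ell)$.

### B. A priori estimates

For $r\ge\ell$, an *$r$-bump* is a function $g$ with $|g|\le1$ and ${\rm Lip}\,g\le1/r$, supported in the interior of $Q$ and in a square of side $10r$.

**Lemma 1.** *For $r$-bumps $g,h$ and any axes,*

$$\|S_g^a\|_4\le C\bar\rho^{1/2},\qquad\|X_g^aX_h^bW\|_4\le C(\bar\rho+B\ell/r).$$

*Proof.* Only $C(r/\ell)^2$ cells contribute, so $(X_g^a)^2W$ and $(X_h^b)^2W$ are everywhere at most $\omega=C\bar\rho$. By (3), $\langle(S^a_g)^2\rangle\le\omega$ and $\langle(S^a_g)^4\rangle\le3\omega\langle(S^a_g)^2\rangle$. This is the first bound.

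For any composition $\Phi$ of the two flows, $\langle e^{W-W\circ\Phi}\rangle=1$. Put $\psi(u)=e^{uX_g^a}S_h^b$. Follow the first flow for time $u$ and the second for time $\pm1$. Taylor's formula gives

$$\langle e^{-uS_g^a\mp\psi(u)}\rangle\le e^{\omega(1+u^2)/2}.$$

Likewise $\langle e^{uS_g^a}\rangle\le e^{\omega u^2/2}$. By Cauchy-Schwarz, $\langle e^{\pm\psi(u)/2}\rangle\le e^{\omega(1+2u^2)/4}$, whence

$$\|\psi(u)\|_4\le C\bar\rho\,(1+u^2).$$

We must bound $\psi'(0)$. On a cell write $g=g_K+\tilde g$ and $h=h_K+\tilde h$, where $g_K,h_K$ are the values at the centre. The cell contributes

$$\sum_d\mathcal R_{bd}(ug_K)\,e^{uX^a_{\tilde g}}X^d_{\tilde h}W_K$$

to $\psi(u)$, where $\mathcal R$ is the rotation matrix about the axis $a$. Replacing $e^{uX^a_{\tilde g}}$ by $1+uX^a_{\tilde g}$ costs $Cu^2B(\ell/r)^3$ per cell. Hence $\psi=\psi_0+O(u^2B\ell/r)$, where $\psi_0$ is a combination of functions $e^{{\rm i}\tau u}$ and $ue^{{\rm i}\tau u}$ with $|\tau|\le1$.

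Fix a Schwartz function $\zeta$ with $\int\zeta(u)e^{{\rm i}\tau u}du={\rm i}\tau$ for $|\tau|\le2$. Then

$$\psi'(0)=\psi_0'(0)=\int\zeta\psi_0\,du=\int\zeta\psi\,du+O(B\ell/r).$$

Taking norms completes the proof. ∎

**Lemma 2.** $B(N)\le(C\bar\beta\ln2N)^3$.

*Proof.* Take $\ell=1$. A derivative of $W_Q$ of order at most three is a sum of joint cumulants of at most three variables $X_{f_1}\cdots X_{f_m}W$. On each unit cell, replace all the functions except $f_m$ by their values at the centre. The total error is $O(\bar\beta)$. Since $X_{f_m}W_K$ is a vector, it suffices to prove

$$\Big\|\sum_K\theta_K\,X_h^dW_K\Big\|_4\le C\bar\beta\ln2N\tag{4}$$

for $|\theta|\le1$ and ${\rm Lip}\,\theta,{\rm Lip}\,h\le2/N$.

Take a Whitney partition of unity $\{\theta^w\}$ of $Q$, with squares of side $r_w$ comparable to their distance from $\partial Q$. Then $\sum r_w\le CN\ln2N$. A boundary layer of bounded width is left over, and it contributes $O(\bar\beta)$.

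Put $g=\theta\theta^w$. Let $h^w$ be $h$ minus its value at the centre of the square, times a cutoff equal to 1 on all cells meeting the support of $g$. For $(a,b,d)$ cyclic,

$$X_g^aX_{h^w}^bW=\sum_Kg_KX_h^dW_K+O(\bar\beta r_w/N).$$

Both $g$ and $Nh^w/r_w$ are bounded multiples of $r_w$-bumps. By Lemma 1 the left side has norm at most $C\bar\beta r_w/N$. Summing over $w$ gives (4). ∎

### C. Decay of the stiffness

**Lemma 3.** *If $n\ge1$ is an integer and $N\ge100^nB^3\ell$, then*

$$\rho(N)\le C\big(\bar\rho^{\,2}/n+\bar\rho^{\,3/2}/\sqrt n\big).$$

*Proof.* Fix $f$ with ${\rm Lip}f\le1/N$ and abbreviate $X^a=X_f^a$, $S^a=S_f^a$. Put $A_a=\langle X^aS^a\rangle$ and $r_k=8^kB\ell$. We bound the variance in (2) from below, using one test variable for each of the scales $r_1,\dots,r_n$.

*(a) Test variables.* Let $\varphi_m$, $m\in r_k\mathbb Z^2$, be the partition of unity by bilinear tent functions. Define

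$$J_k(i,j)=(f(i)-f(j))\sum_{m,m'}\varphi_m(i)\varphi_{m'}(j).$$

The sum is over $|m-m'|_\infty\le2r_k$, with $m\in Q$ at distance at least $10(n+1-k)r_n$ from $\partial Q$. Put

$$D_k^d=\tfrac12\epsilon_{dab}\sum_{i,j}J_k(i,j)L_i^aL_j^b,\qquad Y_k^d=e^WD_k^de^{-W}.$$

The kernel vanishes for $i=j$ and on $\partial Q$. Hence $\langle Y_k^dF\rangle=\langle D_k^dF\rangle$, and in particular $\langle Y_k^d\rangle=0$. The same holds for each term $(m,m')$ separately. Each term of $Y_k$ is a vector that depends only on spins within sup-distance $4r_k$ of $m$.

Write $f(i)-f(j)=(f(i)-f(m))-(f(j)-f(m))$. Each term of $Y_k^d$ then becomes a bounded combination of expressions

$$(r_k/N)\,(S_g^aS_h^b-X_g^aX_h^bW)$$

with $r_k$-bumps $g,h$. By Lemma 1 its $L^2$ norm is at most $C\bar\rho\,r_k/N$. Terms whose points $m$ are more than $8r_k$ apart are orthogonal, and there are at most $C(N/r_k)^2$ terms. Therefore

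$$\langle(Y_k^d)^2\rangle\le C\bar\rho^{\,2}.\tag{5}$$

*(b) Covariances.* Suppose that a vector $F$ depends only on spins in a set where $J_k(i,j)=f(i)-f(j)$. Then

$$D_k^zF^z=(X^xL^y-L^xX^y)F^z=X^xF^x+X^yF^y-X^zF^z,\tag{6}$$

and cyclically. Let $M$ act on triples by $(Mv)_d=v_x+v_y+v_z-2v_d$.

Identity (6) applies to $F^a=X^aW_K$ whenever $K$ is farther than $20nr_n$ from $\partial Q$. There are at most $Cnr_nN/\ell^2$ other cells. Each contributes $O(Br_n\ell/N^2)$ to either side, for a total of $O(n\,64^nB^3\ell/N)=O(1/n)$. Thus

$$\langle Y_k^dS^d\rangle=(MA)_d+O(1/n).\tag{7}$$

For $k<l$, the choice of scales and cutoffs ensures $J_l(i,j)=f(i)-f(j)$ on the support of every term of $Y_k$. So (6) applies with $D_l$ and $F=Y_k$. The integral of $Y_k^ae^{-W}$ vanishes for all boundary spins, and applying $X^a$ to this identity gives $\langle X^aY_k^a\rangle=\langle S^aY_k^a\rangle$. With (7),

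$$\langle Y_l^dY_k^d\rangle=(M^2A)_d+O(1/n)\qquad(k<l).\tag{8}$$

Put $\bar Y=n^{-1}\sum_kY_k^z$. Since ${\rm Var}\,S^z\ge2\langle S^z\bar Y\rangle-\langle\bar Y^2\rangle$, Eqs. (2), (5), (7) and (8) give

$$(X^z)^2W_Q\le\big((1-M)^2A\big)_z-\tfrac1n(M^2A)_z+C\bar\rho^{\,2}/n.\tag{9}$$

*(c) Near isotropy of $A$.* Tile $Q$ by squares $U$ that are unions of cells, with side between $r_0$ and $2r_0$. For an axis $e$ put $G_U^e=\sum_{K\subset U}(X^e)^2W_K$. Squares within $4r_n$ of $\partial Q$ contribute $O(Br_n/N)=O(1/n)$ to $A$.

For any other square, let $g$ be $f$ minus its central value, times a cutoff equal to 1 on $U$ and vanishing at distance $r_0$. The definition of $\rho$ gives

$$(X_g^e)^2W-C\bar\rho(r_0/N)^2\le G_U^e\le C\bar\rho(r_0/N)^2 .$$

Lemma 1 then yields $\|G_U^e\|_2\le C\bar\rho(r_0/N)^2$. In particular $|A_a|\le C\bar\rho$.

For $e=(e_x+e_z)/\sqrt2$, the commutation rules give $L^yG_U^e=G_U^x-G_U^z$. Let $\theta$ equal 1 within distance $r_0$ of $U$, vanish beyond distance $r_n$, and interpolate logarithmically. Then

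$$\langle(S_\theta^y)^2\rangle=\langle(X_\theta^y)^2W\rangle\le C\bar\rho/n .$$

By (3),

$$|\langle G_U^x-G_U^z\rangle|=|\langle S_\theta^yG_U^e\rangle|\le C\bar\rho^{\,3/2}n^{-1/2}(r_0/N)^2 .$$

Summing over $U$ and permuting the axes gives $|A_a-A_b|\le C\bar\rho^{\,3/2}n^{-1/2}$. Since $1-M$ annihilates constant triples, (9) proves the lemma. ∎

**Proposition 1.** *For every $\varepsilon>0$ there is $\ell\le e^{C\beta+C_\varepsilon}$ with $\rho(\ell)\le\varepsilon$.*

*Proof.* Start from $\ell_0=1$ and $\rho(\ell_0)\le u_0=C\bar\beta$. Suppose that $\rho(\ell_k)\le u_k=2^{-k}u_0$ and $u_k\ge1$. Lemma 3, with $n$ a large fixed multiple of $u_k$, gives $\rho(\ell_{k+1})\le u_k/2$. By Lemma 2 we can take

$$\ln\ell_{k+1}\le\ln\ell_k+Cu_k+C\ln(\bar\beta\ln2\ell_k).$$

There are at most $C\ln\bar\beta$ such steps, and $\sum u_k\le C\bar\beta$. By induction, $\ln2\ell_k\le C'\bar\beta$ for a large absolute $C'$. Once $\rho\le1$, one more step with $n$ of order $\varepsilon^{-2}$ finishes the proof. ∎

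## IV. Results and comments

### A. Disorder near the isotropic limit

Here we prove Theorem 1. We expand the anisotropy into dilute defects, as is done for non-smooth interactions in [15]. We then remove the defects scale by scale, grouped into islands in the manner of [16].

Fix $\alpha>6$ with $4(\alpha-3)/9\ge\gamma$. Let $a_{k+1}=a_k^{3/2}$, with $a_0$ large depending on $\alpha$. Take $\ell$ from Proposition 1, with $\varepsilon$ small depending on $\alpha$. Measure lengths in units of $\ell$, with the origin at the given triangle.

By conditioning further, we may assume that the volume is a union of cells containing the disc of radius $R'=cR/\ell$. Integrate out the interiors of the cells. Then $F$ becomes an odd function on the boundary of one cell, still bounded by 1. The weight becomes $\prod_Ke^{-W_K}u_K$, where $u_K$ is $\Gamma$-invariant and

$$|\ln u_K|\le\eta:=C\beta|\delta|\ell^2 .$$

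For large $C_\gamma$ we have $3\eta\le a_0^{-\alpha}$.

A *stage-$k$ weight* is $\prod e^{-W_K}$ times positive factors of three kinds.

1. *Neutral factors* are SO(3)-invariant. Each has a level $j<k$ and is supported in a disc of radius $101a_j$. The centres of level $j$ are more than $5a_{j+1}$ apart.
2. *Defects* are $\Gamma$-invariant. They are indexed by a set $\mathcal A_k$ of cell centres, and each is supported within $a_k$ of its centre.
3. *Frozen factors* are $\Gamma$-invariant. Each is supported in one of the two parts of the frozen region: the disc of radius $3a_k$ about the origin, or the exterior of the disc of radius $R'-3a_k$.

**Lemma 4.** *Consider a disc of radius $a_{k+1}/2$ inside the volume. Multiply the cell factors and neutral factors that meet it, and integrate over its spins outside the concentric disc of radius $202a_k$. Call the result $\mathcal K(\sigma,\sigma')$, where $\sigma$ denotes the inner spins and $\sigma'$ the outer ones. Then $\mathcal K=\mathcal K_0+\mathcal K_1$, where $\mathcal K_0$ is invariant under rotations of $\sigma$ alone, and*

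$$0\le\mathcal K_1\le q_k\mathcal K,\qquad q_k=\tfrac18a_{k+1}^{-\alpha}.$$

*Proof.* Put $r=101a_k$. Call *gaps* the annuli between the radii $2\cdot4^mr$ and $4^{m+1}r$, $m\ge0$, that lie in the large disc. There are at least $\frac15\ln a_{k+1}$ of them, and no factor meets two. Let $Z_m$ be the integral, over the spins in gap $m$, of the factors meeting it.

We need a function $f$ that equals 1 on the inner side of the gap and 0 on the outer side, is constant on the support of each neutral factor, and has ${\rm Lip}f\le C/(4^mr)$. Let $\pi_j$ be the map that collapses the disc of radius $102a_j$ about each level-$j$ centre to that centre. It is radially linear from there out to radius $a_{j+1}$, and the identity elsewhere. It moves points by at most $102a_j$, and its Lipschitz constant is at most $(1-102a_j/a_{j+1})^{-1}$.

For large $a_0$, the composition $\pi=\pi_{k-1}\circ\dots\circ\pi_0$ has Lipschitz constant at most 2 and moves points by at most $a_k$. It collapses every neutral support, because the maps applied before $\pi_j$ move points by at most $a_j$. Take $f=f_0\circ\pi$, where $f_0$ is radial and varies only in the middle half of the gap.

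Now rotate the spins on the inner side by an angle $u$ about any axis, and change variables in the gap by the flow of $X_f$. The neutral factors do not change. As in (2),

$$\partial_u^2\ln Z_m\ge-C\varepsilon .$$

A $2\pi$-periodic function with this property has oscillation at most $C\varepsilon$. Let $\bar Z_m$ be the average of $Z_m$ over all rotations of the inner side. Then

$$Z_m=e^{-C\varepsilon}\bar Z_m+Z_m',\qquad0\le Z_m'\le2C\varepsilon Z_m .$$

Expand the product over the gaps. A term containing some $\bar Z_m$ is invariant under rotations of $\sigma$, as one sees by also rotating the integration variables on the inner side of gap $m$. The only other term is $\mathcal K_1$. It is at most $(2C\varepsilon)^{(\ln a_{k+1})/5}\mathcal K$, which is at most $q_k\mathcal K$ for small $\varepsilon$. ∎

*Stage 0.* Freeze the $u_K$ of the cells that are within $a_0$ of the origin or not inside the disc of radius $R'$. Write each other factor as $e^{-2\eta}+(u_K-e^{-2\eta})$ and expand. The measure becomes a mixture of normalized stage-0 weights, with a defect wherever the second term was chosen. Given the spins, these choices are independent and have probability at most $3\eta$. So $\mathcal A_0$ can be coupled to lie inside a set of independent marks of density $3\eta$.

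*From stage $k$ to stage $k+1$.* An *island* is a nonempty subset of $\mathcal A_k$ of diameter at most $100a_k$, farther than $5a_{k+1}$ from the rest of $\mathcal A_k$. Defects in no island are kept. Choose a base point in each island. If the base point is within $a_{k+1}$ of the frozen region, freeze the factors of the island.

Otherwise, let $u$ be the product of these factors and $\bar u$ its average over global rotations. Apply Lemma 4 about the base point and put

$$v(\sigma')=\int u\,\mathcal K\,d\sigma\Big/\int\bar u\,\mathcal K\,d\sigma .$$

Since $\int u\mathcal K_0=\int\bar u\mathcal K_0$, we have $1-q_k\le v\le(1-q_k)^{-1}$. The function $v$ is $\Gamma$-invariant and supported within $a_{k+1}$ of the base point.

No other defect and no frozen factor meets the disc of Lemma 4. Replacing $u$ by $\bar uv$ therefore leaves the law of the spins outside that disc unchanged, and with it $\langle F\rangle$. Do this for each island in turn. Declare $\bar u$ neutral of level $k$, and expand

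$$v=(1-2q_k)+(v-1+2q_k).$$

The second term, when chosen, is a new defect at the base point. These choices are dominated by fresh independent marks of density $3q_k$. Thus $\langle F\rangle$ is now an average over stage-$(k+1)$ weights.

*Density of defects.* Call a centre $m$ *0-bad* if it is marked at stage 0. Call it *$(k+1)$-bad* if it is marked at stage $k+1$, or if $m$ and some $m'$ with $50a_k<|m-m'|\le6a_{k+1}$ are both $k$-bad.

A point of $\mathcal A_k$ with no other point of $\mathcal A_k$ in that range of distances belongs to an island. By induction, every point of $\mathcal A_k$ is $k$-bad. Being $k$-bad depends only on the marks within distance $7a_k$, so its probability $p_k$ satisfies

$$p_{k+1}\le3q_k+Ca_{k+1}^2p_k^2 .$$

Since $\alpha>6$, induction gives $p_k\le a_k^{-\alpha}$.

*Conclusion.* We may assume $R\ge\xi$, so that there is a $k\ge0$ with $a_{k+1}\le R'/2<a_{k+2}$. Except with probability $Ca_{k+1}^2p_k$, no point of $\mathcal A_k$ lies within $a_{k+1}$ of the origin. In that case apply Lemma 4 about the origin. The term $\mathcal K_0$ contributes nothing to $\langle F\rangle$, because $F$ is odd and the inner frozen factors are $\Gamma$-invariant. The term $\mathcal K_1$ contributes at most $q_k$. Altogether

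$$|\langle F\rangle|\le Ca_k^{3-\alpha}\le C(R'/2)^{-4(\alpha-3)/9}.$$

Absorbing the constants and $\ell$ into $\xi$ proves Theorem 1. ∎

### B. Chirality order

We return to the equilateral lattice and prove Theorem 2. A *row* is a lattice line in one of the three directions, and a *strip* consists of two adjacent rows. Reflections in rows preserve the three sublattices.

For a bounded function $\phi$ of $(s_A,s_B,s_C)$, let $P(\phi)$ be the pressure per triangle of the weight $\prod_\triangle e^{\phi}$. We use three standard facts.

- *Variational principle* [17, Ch. 15]. For a periodic measure, the specific entropy plus the mean of $\phi$, both per triangle, is at most $P(\phi)$. Equality holds exactly for Gibbs states.
- *Entropy formula* [17, Ch. 15]. The entropy per site is the average conditional entropy of a spin given its lexicographic past.
- *Martingale inequality* [18]. Martingale differences satisfy $\|\sum M_m\|_p^2\le(p-1)\sum\|M_m\|_p^2$ for $p\ge2$.

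The next lemma is a chessboard estimate [19], in an infinite-volume form like that of [20]. We prove it because the usual torus argument does not accommodate the three reflection directions at once.

**Lemma 5.** *For bounded $\phi,\psi$, every periodic Gibbs state of $\phi$, and every finite set $\mathcal D$ of triangles,*

$$\Big\langle\exp\sum_{\triangle\in\mathcal D}\psi\Big\rangle\le e^{|\mathcal D|\Delta},\qquad\Delta=P(\phi+\psi)-P(\phi).$$

*Proof.* Consider a periodic pattern that assigns $\phi+\psi$ to a fraction $\vartheta$ of the triangles and $\phi$ to the others. On a cylinder each strip defines a transfer operator $\mathcal T$, and the partition function is at most the product of the norms $\|\mathcal T\|$. Repeating one strip by reflection gives powers of $\mathcal T\mathcal T^*$, with growth rate $\|\mathcal T\|$ per strip. So the pressure of the pattern is at most the average of the pressures of these reflected patterns.

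A reflected pattern is constant along lines normal to the original strip. A strip in a second direction therefore reads the original sequence of triangles with every entry doubled. After $k$ repetitions of the argument, the patterns are constant on stripes of width of order $2^k$, and the average fraction is still $\vartheta$. Letting $k\to\infty$, the original pressure is at most $P(\phi)+\vartheta\Delta$.

Now periodize an arbitrary subset of a box. This proves the lemma for every $\mathcal D$ in the box, up to a factor $e^{O(\text{side})}$, where the constant depends on $\phi$ and $\psi$.

To remove this factor, let $F=\exp\sum_{\mathcal D}\psi$. Take $m$ disjoint translates $F_1,\dots,F_m$, by periods of the state, in a box of side $O(\sqrt m)$. Jensen's inequality and expansion of the product give, for $z>0$,

$$e^{m\langle\ln(1+zF)\rangle}\le\Big\langle\prod_l(1+zF_l)\Big\rangle\le(1+ze^{|\mathcal D|\Delta})^me^{O(\sqrt m)} .$$

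Let $m\to\infty$ and then $z\to0$. ∎

Call a triangle *good* if $|\Sigma_\triangle|\le\eta_0$ and $|s_i^z|\le\eta_0$ at its corners, and *bad* otherwise. Fix $\eta_0$ so small that $|\kappa|\ge0.9$ on good triangles, and good triangles sharing an edge have the same sign of $\kappa$. Put $\phi_t=-\beta h_\triangle+t\,\mathbf 1_{\rm bad}$.

**Lemma 6.** *There is $c_*>0$ such that the following holds for all large $\beta$, with $p=\lfloor c_*\beta^{1/5}\rfloor$ and $t=e^{-p/3}$. If $t\le\delta\le1$, then $P(\phi_t)-P(\phi_0)\le t^4$.*

*Proof.* Let $\nu_0$ be a periodic Gibbs state of $\phi_t$. By the variational principle it suffices to show $\nu_0(\triangle_0\text{ bad})\le t^3$ for each triangle $\triangle_0$.

*(a) Local bound.* Restricting the spins to within $\beta^{-1/2}$ of a ground state gives $P(\phi_t)\ge-C\ln\beta$. Also $P(\phi_t+\beta h/2)\le1$. By Lemma 5, every periodic Gibbs state of $\phi_t$ has $\langle e^{\beta|\Sigma_\triangle|^2/24}\rangle\le\beta^C$. Since $p\ge\ln\beta$,

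$$\|\Sigma_\triangle\|_p\le\mu:=C\sqrt{p/\beta}.$$

*(b) Unfolding.* Take a periodic Gibbs state $\nu$ and a strip. Let $\nu'$ be the measure in which the parallel rows form a Markov chain, and each parallel strip has the $\nu$-law of the chosen one, transported by reflections. Such Markov extensions are used in [21].

The measure $\nu'$ is again a periodic Gibbs state. Indeed, in $\nu'$ the lexicographic past enters only through the previous row and the current row. Conditioning on less increases entropy. Using the upward and downward orders in $\nu$, we see that the specific entropy of $\nu'$, averaged over the choice of strip within a period, is at least that of $\nu$. The mean of $\phi_t$ is preserved by this average. The variational principle then forces every choice of $\nu'$ to be Gibbs.

Unfold repeatedly, alternating between two directions and always using the strip through $\triangle_0$. This gives Gibbs states $\nu_1,\nu_2,\dots$, all with the same law on $\triangle_0$. Let $d_k$ be the direction used to make $\nu_k$, and $n_k$ its normal of length $\sqrt3$.

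*(c) Gradient bound.* For $k\ge2$ and finitely many real coefficients $b_i$, we claim that in $\nu_k$

$$\Big\|\sum_ib_i(s_{i+n_k}-s_i)\Big\|_p\le Cp\mu\Big(\sum_ib_i^2\Big)^{1/2}.\tag{10}$$

We use the forward-backward martingale decomposition [22] in two directions. Two reflection directions are also combined in [23].

Let $\sigma_m$ be the configuration on row $m$. The sites $i$ and $i+n_k$ are mirror images in the row between them, so the sum is

$$\sum_m\big[F_m(\sigma_{m+1})-F_m(\sigma_{m-1})\big]$$

with $F_m$ linear. Given $\sigma_m$, the two terms have the same conditional law. Subtracting their common conditional mean writes the sum as a forward martingale minus a backward one. Hence, for arbitrary functions $G_m$ and $k\ge1$, its norm is at most

$$C\sqrt p\,\Big(\sum_m\|F_m(\sigma_{m+1})-G_m(\sigma_m)\|_p^2\Big)^{1/2}.\tag{11}$$

Suppose first that each row has at most one nonzero coefficient. Choose $G_m$ so that $F_m-G_m=b_i\Sigma_\triangle$. This gives (10) with $\sqrt p$ in place of $p$, for all $k\ge1$.

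In general, reflect the strip $(m,m+1)$ onto the strip through $\triangle_0$, where the law is that of $\nu_{k-1}$. Each site of one row is joined to a site of the other by $\pm n_{k-1}$. Obtain $G_m$ from $F_m$ by substituting these partners. Then $F_m-G_m$ is a sum of the special form for $\nu_{k-1}$. Inserting its bound in (11) proves (10).

*(d) Coherence on large scales.* The $A$-sites of a strip form a zigzag. Consecutive ones differ in spin by at most $2\mu$ in $L^p$, since that difference equals $\Sigma_\triangle-\Sigma_{\triangle'}$. A *run* $I$ is a set of consecutive such sites, and $\bar s_I$ is its mean spin.

We claim that in $\nu_k$, for every run $I$ of $2^{k-1}$ sites in a strip of direction $d_{k+1}$,

$$\|s_i-\bar s_I\|_p\le Ckp\mu\qquad(i\in I).\tag{12}$$

This is trivial for $k=1$. For $k\ge2$, the $A$-sites lie on columns normal to $d_k$. A $d_k$-strip has one $A$-site in each column, and a $d_{k+1}$-strip has two. After shifting $I$ and $i$ by one site if necessary, at a cost $C\mu$, the run $I$ occupies exactly $2^{k-2}$ columns.

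Let $I'$ be a run through $i$, in a $d_k$-strip, occupying the same columns. Up to reflection its law is that of a run in $\nu_{k-1}$, so the inductive bound applies to $s_i-\bar s_{I'}$. The difference $\bar s_I-\bar s_{I'}$ is a sum as in (10), with at most $C4^k$ coefficients of size at most $C2^{-k}$. Its norm is thus at most $Cp\mu$. This proves (12).

Take $k=p+4$, and let $\Omega$ be the disc of radius $2^p$ about $\triangle_0$. Any two $A$-sites $i,j\in\Omega$ belong to runs in $d_k$-strips that occupy the same $2^{k-2}$ columns. By (12) for $\nu_{k-1}$, and by (10),

$$\|s_i-s_j\|_p\le Cp^2\mu\le Cc_*^{5/2}\quad\text{in }\nu_k .$$

The same holds on the other two sublattices.

Fix a constant $\eta_1\ll\eta_0^2$. Let $E$ be the event that all spins in $\Omega$ are within $\eta_1$ of one perfect 120° pattern, lying in any plane. By Markov's inequality and a union bound, for small $c_*$,

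$$\nu_k(E^c)\le C4^p(Cc_*^{5/2}/\eta_1)^p\le e^{-2p}.$$

*(e) Orientation.* Condition on the spins outside $\Omega$, and on those inside up to a common rotation. This determines whether $E$ occurs. The remaining rotation has density proportional to $\exp\sum\phi_t$ with respect to Haar measure.

Let $\mathcal N\asymp4^p$ be the number of bonds in $\Omega$, and $\vartheta$ the angle between the normal of the pattern and the $z$ axis. On $E$,

$$\sum\phi_t={\rm const}-\beta\delta\mathcal N\big[\tfrac14\sin^2\vartheta+O(\eta_1)\big]+O(\beta2^p+t\mathcal N).$$

The last error is $o(\beta\delta\mathcal N)$, because $\delta\ge t=e^{-p/3}$.

If $\triangle_0$ is bad, then $\sin\vartheta\ge\eta_0/2$. Compare with the set $\sin\vartheta\le\eta_0/4$, which has a fixed positive Haar measure. The conditional probability that $\triangle_0$ is bad is at most $Ce^{-c\beta\delta4^p}\le e^{-2p}$. Hence

$$\nu_0(\triangle_0\text{ bad})=\nu_k(\triangle_0\text{ bad})\le2e^{-2p}\le t^3 .\qquad∎$$

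*Proof of Theorem 2.* The hypothesis on $\beta$ makes Lemma 6 applicable, with $t$ as small as we wish. Let $N_{\mathcal D}$ be the number of bad triangles in $\mathcal D$. By Lemma 5, every periodic Gibbs state of the original model satisfies

$$\langle e^{tN_{\mathcal D}}\rangle\le e^{t^4|\mathcal D|}.\tag{13}$$

By Jensen's inequality, a given triangle is bad with probability at most $t^3$. Put $w=\lceil t^{-4/3}\rceil$. The probability of a bad triangle within $10w$ of $\triangle$ or $\triangle'$ is at most $Cw^2t^3=O(t^{1/3})$.

Suppose there is no such triangle and $\kappa_\triangle\kappa_{\triangle'}<0$. Then some chain of bad triangles, consecutive ones sharing a vertex, surrounds $\triangle$ or $\triangle'$, or is infinite.

Divide the lattice into $w\times w$ blocks. The chain leaves the $3\times3$ neighbourhood of each block it visits, so that neighbourhood contains at least $w/2$ bad triangles. For $m$ visited blocks, the union of the neighbourhoods has at most $18mw^2$ triangles, of which at least $mw/18$ are bad. By (13) this has probability at most

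$$\exp[-m(tw/18-18w^2t^4)]\le e^{-cmt^{-1/3}} .$$

There are at most $C^m$ connected sets of $m$ blocks that surround a given triangle or contain a given block. For small $t$, infinite chains therefore have probability zero, and surrounding chains have small total probability. So $\kappa_\triangle\kappa_{\triangle'}\ge0.81$ with probability close to 1, and the theorem follows. ∎

### C. Critical temperatures

#### 1. Order-disorder transition

If $\langle\kappa_\triangle\rangle$ vanished in every Gibbs state, the conditional mean of $\kappa_\triangle$ given the spins at infinity would vanish. Then $\langle\kappa_\triangle\kappa_{\triangle'}\rangle$ would tend to zero with the distance. Theorem 2 therefore gives

$$T_c\ge c\,(1+|\ln(1-\lambda)|)^{-5}\qquad\text{for all }\lambda\in[0,1).$$

Conversely, take $\gamma=3$ in Theorem 1. When $|\ln(1-\lambda)|\ge6C_3$, its hypothesis holds at all $T\ge6C_3/|\ln(1-\lambda)|$. Letting $R\to\infty$ gives $\langle\kappa_\triangle\rangle=0$ in every Gibbs state. This is the upper bound on $T_c$ in (1).

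#### 2. BKT transition

In the same range of temperatures, condition on the spins farther than $|i-j|/2$ from $i$. Theorem 1 gives

$$|\langle s_i^as_j^a\rangle|\le C(\xi/|i-j|)^3,$$

which is summable. This completes the proof of (1).

Theorem 1 also holds for $\lambda>1$, so the easy-axis transitions detected by the spin susceptibilities obey the same upper bound. Thus none of the four lines considered in [5,6] reaches $\lambda=1$ at a positive temperature. Fits of the form $|\ln(1-\lambda)|^{-\alpha}$ with $\alpha<1$, used as a guide in [6], cannot persist asymptotically.

## V. Concluding remarks

The chirality order seen in [4] exists at every easy-plane anisotropy, and the slow fall of the critical temperatures continues all the way to zero. For $T_c$ the rate is determined up to the power of the logarithm. At $\lambda=1$, Theorem 1 gives faster-than-power decay of spin and vector-chirality correlations in the Heisenberg TAF at every temperature.

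The proof of Theorem 1 never uses the sign of the exchange, and it applies unchanged to the square-lattice ferromagnet. There it improves the bound on $T_{\rm BKT}$ from the order $|\ln(1-\lambda)|^{-1/2}$ of [12] to the predicted order, although it gives power-law rather than exponential decay.

Several questions remain open. We have not proved that $T_{\rm BKT}>0$ in the TAF, nor that $T_{\rm BKT}<T_c$. We expect that the exponent 5 in (1) can be replaced by 1. The constants are not evaluated, so the bounds do not compete with simulations at moderate anisotropy. Finally, a transition seen only by rotation-invariant observables, such as the proposed $Z_2$-vortex transition [24], is not excluded.

## References

1. S. Miyashita and H. Shiba, J. Phys. Soc. Jpn. **53**, 1145 (1984).
2. T. Obuchi and H. Kawamura, arXiv:1202.1042.
3. S. E. Korshunov, Phys. Rev. Lett. **88**, 167007 (2002).
4. L. Capriotti, R. Vaia, A. Cuccoli, and V. Tognetti, Phys. Rev. B **58**, 273 (1998).
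5. W. Stephan and B. W. Southern, Can. J. Phys. **79**, 1459 (2001).
6. T. Misawa and Y. Motome, arXiv:1004.4927.
7. S. Hikami and T. Tsuneto, Prog. Theor. Phys. **63**, 387 (1980).
8. OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026), github.com/openai/math.
9. J. Ding, F. Huang, and P. Yang, arXiv:2611.04908.
10. M. Oshikawa, arXiv:2610.41256.
11. C. Garban and N. de Montgolfier, arXiv:2610.16824.
12. Y. R. Pei, arXiv:2611.01532.
13. OpenAI, preprint on the two-dimensional O(4) model (2026), as described in Ref. 12.
14. A. Bach, M. Cicalese, L. Kreutz, and G. Orlando, Calc. Var. **60**, 149 (2021).
15. D. Ioffe, S. Shlosman, and Y. Velenik, Commun. Math. Phys. **226**, 433 (2002).
16. B. Durand, A. Romashchenko, and A. Shen, J. Comput. Syst. Sci. **78**, 731 (2012).
17. H.-O. Georgii, *Gibbs Measures and Phase Transitions* (de Gruyter, Berlin, 1988).
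18. E. Rio, J. Theor. Probab. **22**, 146 (2009).
19. J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, Commun. Math. Phys. **62**, 1 (1978).
20. D. Hadas and R. Peled, *Columnar order in random packings of 2×2 squares on the square lattice*, preprint (2022).
21. S. Goldstein, R. Kuik, and A. G. Schlijper, Commun. Math. Phys. **126**, 469 (1990).
22. T. J. Lyons and W. A. Zheng, Astérisque **157–158**, 249 (1988).
23. M. Aizenman and H. Duminil-Copin, Ann. Math. **194**, 163 (2021).
24. H. Kawamura and S. Miyashita, J. Phys. Soc. Jpn. **53**, 4138 (1984).
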